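\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\sbir}{\mathrm{sb}}
\newcommand{\wt}[1]{\langle #1\rangle}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[The motivic volume in large residue characteristic]{The motivic volume and specialization of birational types in large residue characteristic}
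\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that birational types, and in particular rationality, specialize in smooth and proper families of relative dimension $d$ in mixed and positive characteristic, provided that the residue characteristic exceeds an explicit bound that depends only on $d$. Under such a bound we also construct the birational motivic volume over $p$-adic fields and the Larsen--Lunts morphism in characteristic $p$. The weak factorization theorem is not available in this setting. We replace it by a vanishing theorem for Euler integrals over polyhedra, in which the log discrepancy plays the role of a Morse function.
\end{abstract}

\maketitle

\section{Introduction}
The question behind this paper is how much of the birational geometry of a variety over a valued field survives reduction to the residue field. In residue characteristic $0$, the answer is given by the \emph{motivic volume} of Hrushovski and Kazhdan \cite{HK}, a morphism from the Grothendieck ring of semi-algebraic sets to the Grothendieck ring of varieties over the residue field. Nicaise \cite{Ni} described its kernel by computing the Grothendieck ring of rational polyhedra. Nicaise and Shinder \cite{NS} used the motivic volume to show that stable rationality specializes in smooth and proper families. Kontsevich and Tschinkel \cite{KT} proved the same for rationality, by means of a birational version of the volume; see also \cite{NO}.

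These results require residue characteristic $0$, since they rest on the theory in \cite{HK} or on weak factorization. So they do not apply to reduction modulo a prime. The classical result there is the theorem of Matsusaka and Mumford \cite{MM}, which needs a special fiber that is not ruled, and hence says nothing when both special fibers are ruled. We set
$$C(d)=2(d+1)^d\big((d+3)!\big)^2.$$
Our main result (Theorem \ref{theo:spec}) is the following.

\smallskip
\emph{Consider two smooth and proper schemes of relative dimension $d$, with geometrically connected fibers, over a discrete valuation ring of mixed characteristic $(0,p)$ with $p>C(d)$. If their geometric generic fibers are birational, then so are their geometric special fibers. The same holds in equal characteristic $p>C(d+1)$.}
\smallskip

The bound depends neither on the varieties nor on the birational map. In mixed characteristic, the theorem follows from the existence of the birational motivic volume (Theorem \ref{theo:vol}), which also turns semistable reduction into an obstruction to rationality. As a second application, we construct the morphism of Larsen and Lunts \cite{LL} in dimension at most $d$ and characteristic $p>C(d)$ (Theorem \ref{theo:LL}).

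The central step is Theorem \ref{theo:morse}. We attach to each point of the cone complex of a normal crossings pair the class of its residue field, and integrate with respect to the bounded Euler characteristic of polyhedra. We show that such integrals are invariant under \emph{arbitrary} modifications of pairs, without factoring the modification. To do so, we sweep out the cone complex by sublevel sets of the log discrepancy. The jump at a point is an integral of the same kind in lower dimension. By induction it can be computed on any birational model, and on a suitable model it visibly vanishes. Level sets of the log discrepancy on dual complexes were studied by different means in \cite{NX}, and the bounded Euler characteristic was used to compute motivic volumes in \cite{NP}.

The argument needs a weak form of resolution of singularities, and this is the only place where the bound on $p$ enters. Perry and Schreieder \cite{PS} recently sketched a proof of resolution over perfect fields whose characteristic is large with respect to the dimension. We also need mixed characteristic, so we prove the required statement in Section \ref{sec:comp}. We do not use \cite{PS} and have not compared the proofs. We claim no novelty for the case of a field (Corollary \ref{coro:field}). Our proof combines Albanese's method of projecting from points of high multiplicity \cite{Li}, Mumford's bound on the multiplicities of semistable varieties \cite{Mu}, and the fibration method of \cite{AdJ,BP}.

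Small primes remain out of reach. For stable rationality, our bound depends on the number of added variables. We construct the volume only at the birational level, not with values in the Grothendieck ring of varieties.

\subsection*{Notation}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $R$ is a complete discrete valuation ring with residue field $k$, uniformizer $\varpi$ and fraction field $K$ of characteristic $0$. When we extend $K$, we extend $R$ accordingly. Varieties are integral and separated.

\section{Euler integrals on cone complexes}
\subsection{The bounded Euler characteristic}\label{ss:euler}
A \emph{cone complex} $\Sigma$ is a finite union of rational polyhedral cones glued along faces. We only consider its rational points, and polyhedra are closed and rational. A function $\phi$ from $\Sigma$ to an abelian group is \emph{constructible} if it is a finite sum $\sum_i\beta_i\mathbf 1_{P_i}$, where each $P_i$ is a non-empty polyhedron in one of the cones. We then set $\int\phi=\sum_i\beta_i$. This is well defined, because the bounded Euler characteristic $\chi_b$ is additive and equals $1$ on non-empty polyhedra \cite[\S3.1]{Ni}.

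The relative interior of a polyhedron $P$ without lines has $\chi_b=(-1)^{\dim P}$ if $P$ is bounded, and $\chi_b=0$ otherwise. Fubini's theorem holds for piecewise affine maps, because images and fibers of polyhedra under affine maps are polyhedra.

For $v\in\Sigma$, let $\phi_v$ be the function $w\mapsto\phi(v+\varepsilon w)$, with $0<\varepsilon\ll1$, on the tangent cone of $\Sigma$ at $v$. If $A$ is linear on each cone, we also write $A$ for its derivative on this tangent cone.

\begin{lemma}\label{lemm:jump}
Let $\phi$ be constructible.
\begin{enumerate}
\item If $\phi$ is invariant under positive scaling, then $\int\phi=\phi(0)$.
\item Let $A\geq0$ be linear on each cone. Then $a\mapsto\int_{A\leq a}\phi$ is a right continuous step function with finitely many jumps, all at rational points, and it equals $\int\phi$ for $a\gg0$. Its jump at $a$ is
$$\int_{A(v)=a}\Big(\phi(v)-\int_{A(w)\leq-1}\phi_v(w)\Big).$$
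\end{enumerate}
\end{lemma}
\begin{proof}
In (1), $\phi=\phi_0$ is a combination of indicator functions of closed cones. In (2), we may assume that $\phi=\mathbf 1_P$. The step function then has a single jump, of size $1$, at $\min_PA$. The integrand is the indicator function of the face of $P$ where this minimum is attained.
\end{proof}

\subsection{Normal crossings pairs}
We work over $k$ or over $R$. A \emph{pair} is a regular integral separated scheme $Y$, flat and of finite type over the base, with a strict normal crossings divisor $D$. Over $R$, we require that $D$ contains the special fiber. We usually omit $D$ from the notation, and we call $Y\setminus D$ the \emph{interior}. We write $\omega_Y$ for the dualizing sheaf over the base.

The \emph{strata} are $Y$ and the irreducible components of intersections of components of $D$. A stratum $W$ of codimension $c$ gives a cone $\Q_{\geq0}^c$, and these cones form a complex $\Sigma(Y)$. Every divisor $\Delta$ supported on $D$ defines a function $v\mapsto\Delta(v)$ on $\Sigma(Y)$, linear on each cone. The non-zero points of $\Sigma(Y)$ are the monomial divisorial valuations, with arbitrary rational scaling.

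For a scheme $S$, let $\mathbf B(S)$ be the free abelian group on isomorphism classes of couples formed by a point $s\in S$ and a finitely generated extension of $\kappa(s)$. It is covariant in $S$. An integral $S$-scheme $W$ of finite type has a class $\{W\}$, given by its function field. For $v$ in the relative interior of the cone of $W$, we define two weights in $\mathbf B(Y)$:
$$\wt v=\{W\times\PP^{c-1}\}\quad(v\neq0),\qquad \wt v^+=\{W\times\PP^c\}.$$
We put $\wt0=0$. For $v\neq0$, the weight $\wt v$ is the class of the residue field of $v$. Blowing up a stratum subdivides $\Sigma(Y)$ and preserves the weights.

A \emph{modification} of pairs is a proper morphism $\pi\colon Y'\to Y$ that restricts to an open immersion of the interiors. It induces a map $\rho\colon\Sigma(Y')\to\Sigma(Y)$, linear on each cone, such that $\Delta(\rho(v))=(\pi^*\Delta)(v)$ for all $\Delta$ supported on $D$.

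A fractional ideal that is locally generated by functions invertible on the interior is monomial, so it becomes invertible after a sequence of blow-ups of strata \cite{Go}. We apply this to the coordinate ratios of a projective scheme, and use Chow's lemma, to obtain the following.

\begin{lemma}\label{lemm:dom}
Let $X$ be an integral scheme, proper and flat over the base. Then $X$ has a dense open subset $U$ such that every pair whose interior is open in $U$ maps to $X$ after finitely many blow-ups of strata. Over $R$, if $X_K$ is geometrically integral, the same $U$ works after any finite extension of $K$.
\end{lemma}

\subsection{Log discrepancies}
Let $v$ be a divisorial valuation with center on a pair $Y$. We write $A_Y(v)$ for its log discrepancy with respect to $\omega_Y(D)$.

\begin{lemma}\label{lemm:zar}
We have $A_Y(v)\geq0$, with equality if and only if $v\in\Sigma(Y)$. If $A_Y(v)>0$, then there is a regular local ring $\cO$ in the function field of $Y$, essentially of finite type over $Y$, with regular parameters $x_1,\ldots,x_r,y_1,\ldots,y_s$, where $s\geq1$, such that:
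\begin{enumerate}
\item $v$ is monomial in these parameters, with positive weights;
\item local equations for the components of $D$ are units times monomials in the $x_i$;
\item a local generator of $\omega_Y(D)$ is a monomial in the $x_i$ times a generator of $\omega_{\cO}(\dv(x_1\cdots x_r))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Localize at the center of $v$, blow up the closed point, add the exceptional divisor to the boundary, and repeat. By a lemma of Zariski \cite[Lemma 2.45]{KM}, this yields a finite sequence of regular local rings $(\cO_i,\mathfrak m_i)$, each with a normal crossings boundary, that ends with the valuation ring of $v$. Let $s_i$ be the dimension of $\cO_i$ minus the number of boundary components through its closed point. The formula for the canonical sheaf of a blow-up gives $A_Y(v)=\sum_is_iv(\mathfrak m_i)$. All the $s_i$ vanish exactly when all the centers are strata, that is, when $v\in\Sigma(Y)$.

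Otherwise, let $i$ be the last index with $s_i>0$, and set $\cO=\cO_i$. Complete the boundary equations $x_j$ to a regular system of parameters $x,y$. Then (2) and (3) hold. If there is a next center, it is the generic point of a linear subspace of the exceptional divisor, cut out by some of the $x_j$. Hence this center and all later ones are also strata for the enlarged boundary $\dv(x_1\cdots x_ry_1\cdots y_s)$. This proves (1).
\end{proof}

For a modification $\pi\colon Y'\to Y$, let $A\colon\Sigma(Y')\to\Q_{\geq0}$ be the restriction of $A_Y$. It is the function defined by the effective divisor $K_{Y'}+D'-\pi^*(K_Y+D)$. By Lemma \ref{lemm:zar}, $\Sigma(Y)$ is contained in $\Sigma(Y')$ as the zero locus of $A$, and $\rho$ is the identity on it.

\begin{example}
Let $Y=\A^2_k$ with $D=\dv(x)$, and let $Y'$ be the blow-up at the origin, with the total transform of $D$ as its boundary. Then $\Sigma(Y')$ consists of the monomial valuations with $0\leq v(y)\leq v(x)$. We have $\rho(v)=v(x)$ and $A(v)=v(y)$. The locus $A>0$ in a fiber of $\rho$ is a half-open interval on which $\wt v$ is constant. So the integral of $\wt v$ over it is $0$.
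\end{example}

\section{Invariance under modifications}
\subsection{The vanishing theorem}
We consider the following property of $k$.

\smallskip
$(\mathrm C_n)$\quad Every $k$-variety of dimension at most $n$ has a dense open subset that is the interior of a projective pair.
\smallskip

Assume $(\mathrm C_n)$, and let $U$ be a dense open subset of a variety $X$ of dimension at most $n$. By Nagata compactification and Lemma \ref{lemm:dom}, there is a pair with a proper morphism to $X$ that embeds its interior in $U$. We can apply this to the closure of a graph. Thus two pairs of dimension at most $n$ that are proper and birational over a variety $S$ have a common modification, whose interior is as small as we wish.

\begin{theorem}\label{theo:morse}
Let $\pi\colon Y'\to Y$ be a modification of pairs of dimension $n$, over $k$ or over $R$. Assume $(\mathrm C_{n-1})$. Let $u\in\Sigma(Y)$, with $u(\varpi)>0$ if the base is $R$. Then for every $a\in\Q_{\geq0}\cup\{\infty\}$ we have
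$$\int_{\rho(v)=u,\ 0<A(v)\leq a}\wt v=0\qquad\text{in }\mathbf B(Y).$$
\end{theorem}

The only point with $\rho(v)=u$ and $A(v)=0$ is $u$ itself. So the theorem implies that
\begin{equation}\label{eq:fiber}
\int_{\rho(v)=u}\wt v=\wt u,\qquad\int_{\rho(v)=u,\ A(v)\leq a}\wt v^+=\wt u^+.
\end{equation}

\subsection{Proof of Theorem \ref{theo:morse}}
We argue by induction on $n$, the case $n=0$ being empty. The coefficient of a generator of $\mathbf B(Y)$ can be computed on any open neighborhood of the underlying point of $Y$. So we may assume that the components $D_j$ of $D$ have global equations $f_j$, and that $\omega_Y(D)$ has a generator $\omega$.

By Lemma \ref{lemm:jump}(2), it suffices to show the following for every $v\in\rho^{-1}(u)$ with $A(v)>0$:
\begin{equation}\label{eq:goal}
\psi(v):=\int_{w(f_j)=0\ \forall j,\ \ A(w)\leq-1}\wt{v+\varepsilon w}=\wt v.
\end{equation}
Here $w$ runs over the tangent cone of $\Sigma(Y')$ at $v$.

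After blowing up strata of $Y'$, we may assume that $v$ lies on the ray of a component $E$ of $D'$. Then $E$ is a smooth $k$-variety of dimension $n-1$, proper over the $k$-variety $S=\pi(E)$. The other components of $D'$ make $E$ into a pair. The tangent cone at $v$ is $\Q\times\Sigma(E)$, and the weight in \eqref{eq:goal} at a point $(t,w)$ is $\wt w^+$.

Let $z$ be a rational function on $Y'$ of order $1$ along $E$. Set $m_j=\mathrm{ord}_E(f_j)$ and $\alpha=A_Y(\mathrm{ord}_E)$, and define
$$g_j=(z^{-m_j}f_j)|_E,\qquad\eta=\mathrm{Res}_E(z^{-\alpha}\omega).$$
These are non-zero rational functions and a non-zero rational top form on $E$.

\subsubsection*{Step 1: a birational invariant}
Call a pair $E'$ over $k$ \emph{admissible} if it is proper over $S$, has function field $k(E)$, and the $g_j$ and $\eta$ have no zeros or poles on its interior. Let $A_\eta$ be the function on $\Sigma(E')$ defined by the divisor of $\eta$ as a rational section of $\omega_{E'}(D_{E'})$. Set
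$$I(E')=\int\wt w^+\ \in\mathbf B(S),$$
where the integral is taken over the points $(t,w)\in\Q\times\Sigma(E')$ that satisfy
\begin{equation}\label{eq:region}
m_jt+w(g_j)=0\ \text{ for all }j,\qquad\alpha t+A_\eta(w)\leq-1.
\end{equation}

Let $E''\to E'$ be a modification, with associated maps $\rho'$ and $A'$. On $\Sigma(E'')$ we have $w(g_j)=\rho'(w)(g_j)$ and $A_\eta=A_\eta\circ\rho'+A'$. Hence the fiber of the region for $E''$ over a point $(t,w)$ is empty if $(t,w)$ does not satisfy \eqref{eq:region}. Otherwise it is of the form $\{\rho'=w,\ A'\leq a\}$ with $a\geq0$. By induction, \eqref{eq:fiber} and Fubini, $I(E'')=I(E')$. Admissible pairs have common modifications by $(\mathrm C_{n-1})$. So $I=I(E')$ does not depend on $E'$.

\subsubsection*{Step 2: $\psi(v)=I$}
Consider the following divisors on $E$:
\begin{gather*}
\Delta_j=(\pi^*D_j-m_jE)|_E,\qquad N=(\dv z-E)|_E,\\
\Delta=(K_{Y'}+D'-\pi^*(K_Y+D)-\alpha E)|_E.
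\end{gather*}
The region in \eqref{eq:goal} is given by $m_jt+\Delta_j(w)=0$ and $\alpha t+\Delta(w)\leq-1$.

Choose an admissible modification $E'\to E$ whose boundary contains the preimage of the support of $N$. Let $\rho'$ and $A'$ be the associated maps. As in Step 1, $\psi(v)$ is the integral of $\wt w^+$ over the points $(t,w)\in\Q\times\Sigma(E')$ with
$$m_jt+\Delta_j(\rho'(w))=0,\qquad\alpha t+\Delta(\rho'(w))+A'(w)\leq-1.$$
On $E$ we have $\dv g_j=\Delta_j-m_jN$. By adjunction, the divisor of $\eta$ as a section of $\omega_E(D_E)$ is $\Delta-\alpha N$. So the substitution $t\mapsto t+N(w)$ transforms this region into \eqref{eq:region}. Thus $\psi(v)=I$, for every choice of $z$.

\subsubsection*{Step 3: $I=\wt v$}
Take $\cO$, $x$ and $y$ as in Lemma \ref{lemm:zar}. Let $\kappa$ be the residue field of $\cO$, and let $M$ be the lattice of Laurent monomials in $x$ and $y$. Choose a basis $z,z_1,\ldots,z_q$ of $M$ with $\mathrm{ord}_E(z)=1$ and $\mathrm{ord}_E(z_i)=0$. Then $k(E)=\kappa(z_1,\ldots,z_q)$.

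We can write $f_j$ as a unit with residue $c_j\in\kappa^*$ times a monomial $x^{\beta_j}$. We can also write $\omega=x^\beta y_1\cdots y_s\,\omega_0$, where $\omega_0$ generates $\omega_{\cO}(\dv(x_1\cdots x_ry_1\cdots y_s))$. A sequence of blow-ups of strata over $\mathrm{Spec}\,\cO$ realizes $v$ as a smooth and proper toric variety over $\kappa$, and $\omega_0$ still generates the logarithmic canonical sheaf upstairs. So the residue of $\omega_0$ has no zeros or poles as a logarithmic form on this toric variety. It therefore equals
$$\eta_0\wedge d\log z_1\wedge\ldots\wedge d\log z_q$$
for some top form $\eta_0$ of $\kappa/k$.

By $(\mathrm C_{n-1})$, there is a pair $Z$, proper over $S$ and with function field $\kappa$, on whose interior $\eta_0$ and the $c_j$ have no zeros or poles. Then $E'=Z\times(\PP^1)^q$, with the toric boundary on the second factor, is admissible. We identify $\Q\times\Sigma(E')$ with $\mathrm{Hom}(M,\Q)\times\Sigma(Z)$, where $t$ is the value on $z$. For a point $(\lambda,w)$, the conditions \eqref{eq:region} become
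$$\lambda(x^{\beta_j})+w(c_j)=0,\qquad\lambda(x^\beta)+\lambda(y_1)+\ldots+\lambda(y_s)+A_{\eta_0}(w)\leq-1,$$
and the weight depends only on $w$.

Since $s\geq1$, we can first integrate over $\lambda(y_1)$. This variable occurs only in the inequality, so it ranges over a closed half-line, which has $\chi_b=1$. The remaining integrand is invariant under positive scaling. By Lemma \ref{lemm:jump}(1), its integral is its value at the origin, which is $\{Z\times\PP^q\}=\{E\}=\wt v$. This proves \eqref{eq:goal}. \qed

\section{Compactifications in large residue characteristic}\label{sec:comp}
\subsection{Statement}
\begin{theorem}\label{theo:comp}
Let $U$ be a geometrically integral $K$-variety of dimension $d$, and assume that $p>C(d)$. After a finite extension of $K$, some dense open subset of $U$ is the interior of a projective pair that is log smooth over $R$.
\end{theorem}

\begin{corollary}\label{coro:field}
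If $p>C(d)$, then $(\mathrm C_d)$ holds.
\end{corollary}
\begin{proof}
After shrinking, the given $k$-variety is the special fiber $U$ of a connected smooth affine scheme $\cU$ over the Witt vectors of $k$. Choose a flat projective compactification $\cX$ of $\cU$ whose boundary is the support of a Cartier divisor. By Theorem \ref{theo:comp} and Lemma \ref{lemm:dom}, after base change there is a projective pair $Y\to\cX$ whose interior is open in $\cU_K$. One component $X$ of its boundary maps birationally to the closure of $U$.

Remove all the other boundary components from $Y$. What remains maps birationally to the regular scheme $\cU$, without exceptional divisors. By purity, this map is an open immersion. So $X$, with the induced boundary, is a projective pair whose interior is open in $U$.
\end{proof}

To prove Theorem \ref{theo:comp}, we construct a fibration in curves whose ramification is tame. We write $c_1=(d+3)!$.

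\subsection{Semistable lattices}
Let $V$ be a finite-dimensional vector space, and let $P\neq0$ be a homogeneous polynomial on $V^r$. Given a decomposition $V=W\oplus W'$, we expand
$$P(s+\varepsilon s')=\varepsilon^eP_e(s,s')+\text{higher order terms},\qquad s\in W^r,\ s'\in(W')^r,$$
with $P_e\neq0$. We call $e$ the \emph{order of $P$ along $W$}. A \emph{leading coefficient} of $P$ on $W$ is a non-zero polynomial of the form $P_e(-,s')$. It is homogeneous of degree $\deg P-e$.

\begin{lemma}\label{lemm:git}
Let $V$ and $P$ be defined over $K$, and let $c$ be an integer with $\deg P<c\dim V$. After a finite extension of $K$, there are a subspace $W$ of codimension at most $\deg(P)/c$, an iterated leading coefficient $P_W$ of $P$ on $W$, and a lattice $\cW\subset W$ with the following property. If $P_W$ is scaled to be primitive with respect to $\cW$, then its reduction has order at most $c+1$ along every hyperplane of $\cW\otimes k$.
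\end{lemma}
\begin{proof}
Among all iterated leading coefficients $(W,P_W)$ over $\overline K$, including $(V,P)$, choose one that minimizes $\deg P_W+c\codim W$. Then $\codim W\leq\deg(P)/c$. Set $n=\dim W$.

Let $e_1,\ldots,e_n$ be any basis of $W$. Take successive leading coefficients along the flag $\langle e_1,\ldots,e_j\rangle$, for $j=n-1,\ldots,0$. This produces a monomial of $P_W$, of degree $a_i$ in the coordinates dual to $e_i$. By minimality, it satisfies
$$a_{j+1}+\ldots+a_n\leq c(n-j)\qquad(0\leq j<n).$$
In particular, $\deg P_W\leq cn$. For all weights $0=\lambda_1\leq\ldots\leq\lambda_n$, summation by parts gives $\sum a_i\lambda_i\leq c\sum\lambda_i$.

Let $Q$ be a product of $(c+1)n-\deg P_W$ linear forms in general position, on one further copy of $W$. For $j\geq1$, at most $n-j$ of these forms vanish on $e_1,\ldots,e_j$. So $Q$ has a monomial of weight at most $\sum\lambda_i$. Thus $P_WQ$ has degree $(c+1)n$, and it has a monomial of weight at most $(c+1)\sum\lambda_i$. By the Hilbert--Mumford criterion, it is semistable for $\mathrm{SL}(W)$.

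Fix any lattice in $W$, and let $T$ be the closure of the orbit of $[P_WQ]$ in the projective space of polynomials over $R$. By Seshadri's theorem \cite{Se}, the semistable locus of $T$ surjects onto a projective $R$-scheme. Hence it meets the special fiber. Since $T$ is flat, a semistable point of the special fiber lifts to a point of the orbit over a finite extension. Equivalently, $P_WQ$ has semistable reduction with respect to some lattice $\cW$. Now apply the Hilbert--Mumford criterion to this reduction, with the weights $(0,\ldots,0,1)$.
\end{proof}

\subsection{Local projections}
Let $\cX$ be an integral flat $R$-scheme of finite type and relative dimension $d$, and let $x$ be a closed point of $\cX_k$. For $f_1,\ldots,f_d\in\cO_{\cX_k,x}$, we write $e_x(f_1,\ldots,f_d)$ for the Hilbert--Samuel multiplicity of the ideal that they generate. It is $0$ for the unit ideal, and $\infty$ if $x$ is a non-isolated zero. This number is upper semicontinuous in algebraic families.

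For a quasi-finite morphism $g\colon\cX\to\A^d_R$, the number $e_x(g-g(x))$ is the \emph{local degree} of $g$ at $x$, that is, the generic rank of the induced extension of henselian local rings.

\begin{prop}\label{prop:local}
Let $U$ be as in Theorem \ref{theo:comp}, with $d\geq1$. After a finite extension of $K$, there is a normal projective model $\cX$ of $K(U)$ over $R$, with reduced special fiber, such that the following holds. Every point of $\cX_k$ has an open neighborhood $\cU$, with a quasi-finite morphism $g\colon\cU\to\A^d_R$ and a polynomial $b\in R[y_1,\ldots,y_d]$, such that:
\begin{enumerate}
\item at every closed point $x\in\cU_k$, the local degree of $g$ and the order of $\overline b$ at $g(x)$ are at most $c_1$;
\item on the locus $b\circ g\neq0$ in $\cU_K$, the morphism $g$ is \'etale and the birational map to $U$ is an open immersion.
\end{enumerate}
\end{prop}
\begin{proof}
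After shrinking, $U$ is an affine open subset of a smooth projective variety $X$ with a very ample divisor $L$. We may also assume that $L$ and $\omega_X$ are trivial on $U$, and that $\cO(U)$ is generated by units $h_i$.

Let $m\gg0$, and let $W\subset H^0(X,mL)$ be a subspace that maps $X$ birationally onto a variety $X_W$ of degree $n_W$. We say that two non-zero homogeneous polynomials $P'$ on $W^{d+1}$ and $P''$ on $W^d$ \emph{control} $W$ if:
\begin{itemize}
\item[(a)] $P'$ vanishes on every tuple with a common zero outside the base locus $\mathrm{Bs}(W)$;
\item[(b)] every tuple $s$ with $P''(s)\neq0$ has $n_W$ simple common zeros in $U\setminus\mathrm{Bs}(W)$.
\end{itemize}

\subsubsection*{Step 1: control passes to leading coefficients}
Let $W\subset V$ be two birational subspaces, and assume that $P'$ and $P''$ control $V$.

Suppose that $s\in W^{d+1}$ vanishes at a point $x\notin\mathrm{Bs}(W)$. Choose $w\in W$ with $w(x)\neq0$. For any $s'$, the tuple $s+\varepsilon(s'-s'(x)w/w(x))$ vanishes at $x$, so that $P'$ vanishes on it. The lowest term in $\varepsilon$ gives $P'_e(s,s')=0$. This proves (a).

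For (b), let $\Omega$ be the open set of triples $(\varepsilon,s,s')$ where $\varepsilon^{-e}P''(s+\varepsilon s')\neq0$. Let $\Omega_0$ be the divisor $\varepsilon=0$ in $\Omega$. The simple zeros of $s+\varepsilon s'$ in $U$ form an \'etale $\Omega$-scheme $\mathcal I$. Over $\Omega\setminus\Omega_0$, those outside $\mathrm{Bs}(V)$ form a finite \'etale cover. Let $N$ be the normalization of $\Omega$ in this cover. By Abhyankar's lemma, $N$ is smooth, and the components of the preimage of $\Omega_0$ are pairwise disjoint.

A general $s\in W^d$ has $n_W$ simple zeros in $U\setminus\mathrm{Bs}(W)$. They single out a union $N_0$ of unramified components, which is finite \'etale of degree $n_W$ over $\Omega_0$. The $h_i$ and the Jacobian determinant of $s+\varepsilon s'$ are units on $N$ away from $\varepsilon=0$, and also at the generic points of $N_0$. So they are units along $N_0$. Hence a neighborhood of $N_0$ maps to $\mathcal I$. This map is \'etale and generically injective, and thus an open immersion.

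No point of $N_0$ maps to a point $x_0\in\mathrm{Bs}(W)$. Otherwise $N_0$ would coincide locally with the section $\{x_0\}\times\Omega_0$ of $\mathcal I|_{\Omega_0}$, which is false at its generic points. This proves (b).

\subsubsection*{Step 2: the choice of a linear system}
Let $V=H^0(X,mL)$, and let $P'$ be the Chow form of $X$. Let $P''$ be the product of the Chow form of the divisor $X\setminus U$ and the equation of the irreducible hypersurface of tuples with a non-simple zero. These polynomials control $V$. By the Riemann--Hurwitz formula on a curve section, the degree of $P''$ in each of its $d$ arguments is at most
$$\big(K_X+(d+1)mL+(X\setminus U)\big)\cdot(mL)^{d-1}.$$
So $P=P'P''$, viewed as a polynomial on $V^{2d+1}$, has degree at most $((d+1)^2d!+o(1))\dim V$.

Apply Lemma \ref{lemm:git} with $c=(d+3)(d+1)^2d!$, so that $c+1\leq c_1$. For large $m$, the resulting subspace $W$ satisfies
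$$(d+2)\codim W<h^0(X,(m-1)L).$$
Choose $a_0,\ldots,a_{d+1}\in H^0(X,L)$ whose ratios generate $K(X)$. By the inequality, there is a section $t\neq0$ of $(m-1)L$ with $ta_i\in W$ for all $i$. So $W$ is birational, and so are the intermediate subspaces. By Step 1, $P_W=P'_WP''_W$, where the two factors control $W$. We scale both factors to be primitive.

\subsubsection*{Step 3: the charts}
Let $\cX$ be the normalization of the closure of $X_W$ in $\PP(\cW)$. After a finite extension of $K$, its special fiber is reduced \cite{BLR}. Let $x\in\cX_k$ be a closed point, and let $H\subset\cW\otimes k$ be the hyperplane of sections that vanish at $x$. Choose $s_0\in\cW$ that does not vanish at $x$, and $s_1,\ldots,s_d\in\cW$ whose reductions are general in $H$. Set
$$g_i=s_i/s_0,\qquad b(y)=P''_W(s_1-y_1s_0,\ldots,s_d-y_ds_0).$$
The order of $\overline b$ at $0$ is the order of $\overline{P''_W}$ along $H$, so it is at most $c_1$.

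The Chow form of $X_W$ divides $P'_W$, and it reduces to the Chow form $\mathrm{Ch}$ of the push-forward of the cycle $\cX_k$. The polynomial $\mathrm{Ch}(\overline s_1,\ldots,\overline s_d,-)$ is the product of the evaluation maps at the zeros of $\overline s_1,\ldots,\overline s_d$, counted with multiplicities. Since $\mathrm{Ch}$ is $\mathrm{SL}_{d+1}$-invariant, its order along $H$ can be computed in the last argument. So this order is at least $e_x(g)$, and $e_x(g)\leq c_1$. By semicontinuity, (1) holds on a neighborhood $\cU$ of $x$ on which $g$ is quasi-finite.

Let $\xi$ be a geometric point of $\cU_K$ with $b(g(\xi))\neq0$. The tuple $(s_i-g_i(\xi)s_0)_i$ has $n_W$ simple zeros in $U\setminus\mathrm{Bs}(W)$. Near these zeros, $U\to\cX_K$ is an open immersion, by Zariski's main theorem. By B\'ezout's theorem, the tuple has no other isolated zeros on $\cX_K$. So $\xi$ is one of them, and (2) follows.
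\end{proof}

\subsection{A global projection}
A general linear projection can be badly ramified at special points. We avoid this by using forms of higher degree, as in Tougeron's codimension estimates for jets. Set $\mu=2(d+1)^dc_1$, so that $C(d)=c_1\mu$. Let $T$ be the space of $d$-tuples of polynomials in $k[y_1,\ldots,y_d]$ of degree at most $d+1$ without constant term.

\begin{lemma}\label{lemm:jets}
Assume that $p>d+1$, and let $b\in k[[y]]$ have order at most $c_1$. For all $f\in T$ outside a closed cone of codimension at least $d+1$, the ideals
$$(f_1,\ldots,f_d)\qquad\text{and}\qquad(f_1,\ldots,f_{d-1},\,b^{d+1}\mathrm{Jac}(f))$$
have colength at most $\mu$ in $k[[y]]$.
\end{lemma}
\begin{proof}
After a linear change of coordinates, $b(0,\ldots,0,y_d)$ has order at most $c_1$. We bound the colengths of $(f)$, of $(f_1,\ldots,f_{d-1},b)$ and of $(f_1,\ldots,f_{d-1},\mathrm{Jac}(f))$ by $(d+1)^d$, $(d+1)^{d-1}c_1$ and $d^2(d+1)^{d-1}$, respectively. This suffices, by additivity of intersection multiplicities. Each bound fails on a closed cone. So it is enough to bound the codimension of this cone inside one linear subspace of $T$.

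For the first two bounds, take $f_i=q_i(y_i)$. Both bounds hold unless some $q_i$ is zero, which is a condition of codimension $d+1$.

For the third, take $f_i=q_i(y_i)+r_i(y_d)$ for $i<d$, and $f_d=r_d(y_d)$. Then $\mathrm{Jac}(f)=r_d'\prod_{i<d}q_i'$. Suppose that no $q_i$ and no $r_i$ is zero. Near the origin, the vanishing of $\mathrm{Jac}(f)$ forces some $y_i$ to vanish. The equations $f_1=\ldots=f_{d-1}=0$ then force $y_d=0$, and next $y=0$. So the zero is isolated, and B\'ezout's theorem gives the bound.
\end{proof}

\begin{prop}\label{prop:global}
Let $\cX$ be as in Proposition \ref{prop:local}, and assume that $p>C(d)$. There are a finite morphism $\phi\colon\cX\to\PP^d_R$ and a reduced divisor $\cB\subset\cX$, flat over $R$, such that:
\begin{enumerate}
\item on $\cX_K\setminus\cB$, the morphism $\phi$ is \'etale and the birational map to $U$ is an open immersion;
\item $\phi(\cB)$ is disjoint from the section $(0:\ldots:0:1)$, and projecting from this section gives a finite morphism $\cB\to\PP^{d-1}_R$;
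\item $\phi$ and $\cB\to\PP^{d-1}_R$ have local degree at most $C(d)$ at every closed point.
\end{enumerate}
\end{prop}
\begin{proof}
Let $F_0,\ldots,F_d$ be sections of a high power of an ample line bundle on $\cX$, with general reductions. They define a finite morphism $\phi$. Let $\cB$ be the closure of the union of the prime divisors of $\cX_K$ along which $\phi$ is ramified, or along which $\cX_K\dashrightarrow U$ is not generically an isomorphism. We may assume that $U$ is smooth and affine. Then (1) holds by purity.

Cover $\cX_k$ by finitely many charts $(\cU,g,b)$. As $\cU_k$ is reduced and $c_1<p$, the morphism $g$ is \'etale at the generic points of $\cU_k$. On the generic fiber, $g$ is \'etale away from $b=0$, and logarithmic derivations lift through tame ramification. Since $\cU$ is normal, the derivations $\delta_i=b\,\partial/\partial g_i$ are regular on $\cU$.

On the locus $F_l\neq0$, let $f_1,\ldots,f_d$ be the ratios $F_j/F_l$ with $j\neq l$, in increasing order of $j$. Put $\Theta=b\cdot\det(\delta_if_j)$. Then $\Theta$ vanishes on $\cB$.

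By Bertini's theorem, the zeros of $F_0,\ldots,F_{d-1}$ on $\cX_k$ are simple, and they lie in the dense open set where $g$ is \'etale and $\overline b\neq0$. At these points $\phi$ is \'etale and $\Theta$ is a unit. So $\cB$ avoids them. At every other closed point $x$ we can take $l<d$. We claim that
\begin{equation}\label{eq:bound}
e_x(f-f(x))\leq C(d),\qquad e_x\big(f_1-f_1(x),\ldots,f_{d-1}-f_{d-1}(x),\Theta\big)\leq C(d).
\end{equation}
By the associativity formula, the second number bounds the local degree of $\cB\to\PP^{d-1}_R$ at $x$. So the claim implies (2) and (3).

Fix $x$ and the reduction of $F_l$. The reductions of the remaining $F_j$ for which \eqref{eq:bound} fails form a closed cone $\mathcal S$ in a vector space. Set $y=g-g(x)$. If $f$ is a tuple in $T$, regarded as a function of $y$, then $\Theta=b^{d+1}\mathrm{Jac}(f)$. If moreover $f$ satisfies the conclusion of Lemma \ref{lemm:jets}, then \eqref{eq:bound} holds, because $g$ has local degree at most $c_1$.

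In that case, both ideals in \eqref{eq:bound} contain $(y)^\mu$. By Nakayama's lemma, they do not change when $f$ is altered by elements of $(y)^{\mu+2}$. If the power of the line bundle is high enough, its sections surject onto $\cO_{\cX_k,x}/(y)^{\mu+2}$ for all $x$. So there is a linear map from $T$ to our vector space under which the preimage of $\mathcal S$ has codimension at least $d+1$. Every component of $\mathcal S$ passes through the origin, so $\mathcal S$ has codimension at least $d+1$. Since $x$ varies in dimension $d$, general sections satisfy \eqref{eq:bound} at all points.
\end{proof}

\subsection{Proof of Theorem \ref{theo:comp}}
We use two results from logarithmic geometry.
\begin{itemize}
\item A projective log smooth $R$-scheme has a projective log blow-up that is a pair \cite{Ka,Niz}.
\item (Gabber's modification theorem.) Let a finite group $G$ act on a projective log smooth $R$-scheme $\mathscr C$. Assume that it acts freely on the interior, and that its inertia groups have order prime to $p$. Then there is an equivariant projective modification $\mathscr C'\to\mathscr C$, which is an isomorphism over the interior, such that $\mathscr C'/G$ is log smooth over $R$ with the same interior as $\mathscr C/G$. See \cite[Exp.~VIII, Theorems 1.1 and 5.6.1, and Exp.~X, Theorem 1.1]{IT}.
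\end{itemize}

We also use the following observation. Consider a finite surjective morphism to a normal proper $R$-scheme, whose local degrees at closed points are smaller than $p$. The inertia groups of its Galois closure act faithfully on the geometric generic fiber, with orbits of size smaller than $p$. So they have order prime to $p$. This remains true after extending $K$ and on every normal model that dominates the target, since the new inertia groups are subgroups of the old ones.

We argue by induction on $d$, the case $d=0$ being trivial. Take $\phi$ and $\cB$ as in Proposition \ref{prop:global}. Let $z$ be the affine coordinate $F_d/F_0$ on the fibers of $\PP^d\dashrightarrow\PP^{d-1}$. Let $a_1,\ldots,a_n$ be the distinct elements among $0$, $1$ and the values of $z$ on the geometric generic fiber of $\cB\to\PP^{d-1}_R$. They generate a Galois extension of $K(\PP^{d-1})$.

Choose a dense open subset $U_1$ of the torus of $\PP^{d-1}_K$ over which this extension is \'etale, the $a_i$ are regular and pairwise distinct, and $\phi(\cB)$ is contained in the union of their graphs. By induction and Lemma \ref{lemm:dom}, after extending $K$ there is a projective log smooth pair $Q$ that maps to $\PP^{d-1}_R$ and whose interior is open in $U_1$. Let $\widetilde Q$ be its normalization in the field generated by the $a_i$, and let $G$ be the Galois group. By the observation, the cover $\widetilde Q\to Q$ is tame. So $\widetilde Q$ is log smooth, by Abhyankar's lemma.

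The points $\infty,a_1,\ldots,a_n$ define a $G$-equivariant map from the interior of $\widetilde Q$ to $M_{0,n+1}$. Their cross-ratios are units on the interior, and cross-ratios embed $\overline M_{0,n+1}$ in a product of projective lines \cite{GHP}. So the map extends to $\overline M_{0,n+1}$ after an equivariant log blow-up of $\widetilde Q$. Let $\mathscr C$ be the pull-back of the universal stable curve, with the marked points added to the boundary. It is projective and log smooth over $R$. The group $G$ acts on it tamely, and freely on the interior. The quotient of the interior is an open subset of $\PP^d_K\setminus\phi(\cB)$ that is contained in the torus.

Gabber's theorem, followed by log blow-ups, now gives a projective log smooth pair $P$ that has this interior and maps to $\PP^d_R$. The normalization of $P$ in $K(U)$ is \'etale over the interior, and it is tame by the observation. Hence it is log smooth. Its interior is open in $\cX_K\setminus\cB$, and therefore in $U$. A last log blow-up makes it a pair. \qed

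\section{Application: the motivic volume and specialization}
\subsection{The birational motivic volume}
For a field $F$, we write $\Bir^d_F$ for the set of birational types of $F$-varieties of dimension $d$.

\begin{definition}
A \emph{toroidal model} of a $\overline K$-variety $X$ is a proper log smooth scheme $\cX$ over a finite extension of $R$, with a fine and saturated Zariski log structure and reduced special fiber, whose geometric generic fiber is birational to $X$.
\end{definition}

Smooth models and strictly semistable models are toroidal.

\begin{theorem}\label{theo:vol}
Assume that $p>C(d)$. There is a unique group morphism
$$\Vol\colon\Z[\Bir^d_{\overline K}]\to\Z[\Bir^d_k]$$
such that, for every $\overline K$-variety $X$ of dimension $d$ and every toroidal model $\cX$ of $X$,
\begin{equation}\label{eq:vol}
\Vol(\{X\})=\sum_W(-1)^{\codim W}\{W\times\PP^{\codim W}_k\}.
\end{equation}
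Here $W$ runs over the logarithmic strata of $\cX_k$ that are not contained in the horizontal part of the boundary, and the codimension is taken in $\cX_k$.
\end{theorem}
\begin{proof}
A log smooth model acquires a reduced special fiber after a finite saturated base change \cite{Ts}. So toroidal models exist, by Theorem \ref{theo:comp}. Further base change does not affect their strata. It remains to show that the right hand side of \eqref{eq:vol} is independent of $\cX$.

Define the weights $\wt v$ on the cone complex of $\cX$ by the same formula as for pairs. The slice $v(\varpi)=1$ of the cone of $W$ has dimension $\codim W$, and it is bounded precisely for the strata in \eqref{eq:vol}. By Section \ref{ss:euler}, the right hand side of \eqref{eq:vol} is therefore
$$\int_{v(\varpi)=1}\wt v.$$
This integral is invariant under log blow-ups, because they subdivide the cone complex and preserve the weights.

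Let $\cX_1$ and $\cX_2$ be toroidal models of $X$. We apply Theorem \ref{theo:comp} and Lemma \ref{lemm:dom} to the closure of the graph of the birational map between them. After extending $K$, we get a pair $Y$ that dominates both models and whose interior is open in both interiors. Choose log blow-ups $Y_i\to\cX_i$ that are pairs. The ideals that we blow up become monomial on $Y$. So, after blowing up strata of $Y$, we have modifications $Y\to Y_i$.

These pairs have dimension $d+1$, and $(\mathrm C_d)$ holds by Corollary \ref{coro:field}. By \eqref{eq:fiber} and Fubini, the integral for $Y$ equals the integral for $Y_i$, for $i=1,2$.
\end{proof}

In particular, suppose that a variety of dimension $d$ has strictly semistable reduction at a prime $p>C(d)$, and that the sum \eqref{eq:vol} differs from $\{\PP^d_k\}$. Then the variety is not geometrically rational.

\subsection{Specialization of birational types}
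\begin{theorem}\label{theo:spec}
Let $X$ and $X'$ be smooth and proper schemes of relative dimension $d$, with geometrically connected fibers, over a Noetherian scheme $S$. Let $s\in S$ be a specialization of $t\in S$, and assume that $\kappa(s)$ has characteristic $p>0$. Assume that $p>C(d)$ if $\kappa(t)$ has characteristic $0$, and that $p>C(d+1)$ otherwise. If the geometric fibers of $X$ and $X'$ over $t$ are birational, then so are their geometric fibers over $s$.
\end{theorem}
\begin{proof}
We may assume that $S$ is the spectrum of a complete discrete valuation ring with algebraically closed residue field $k$, and that the generic fibers are birational. In mixed characteristic, Theorem \ref{theo:vol} gives $\{X_k\}=\{X'_k\}$.

In equal characteristic, $S=\mathrm{Spec}\,k[[\tau]]$. The two families descend to a finitely generated subalgebra of $k[[\tau]]$, and their fibers are birational over a dense open subset of its spectrum. Choose a curve that passes through the given closed point and meets this subset, and normalize it. We may then assume that $S$ is a smooth $k$-curve, that $s=\dv(\tau)$, and that $X$ and $X'$ are birational over $S$.

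The pairs $(X,X_s)$ and $(X',X'_s)$ have a common modification $Y$, by $(\mathrm C_{d+1})$. By \eqref{eq:fiber}, the integral of $\wt v$ over the slice $v(\tau)=1$ of $\Sigma(Y)$ is equal to both $\{X_s\}$ and $\{X'_s\}$.
\end{proof}

Taking for $X'$ a projective space, we obtain the following.

\begin{corollary}
A smooth and proper geometrically rational variety of dimension $d$ over a number field has geometrically rational reduction at every place of good reduction with residue characteristic $p>C(d)$. If $p>C(d)$, every lift to characteristic $0$ of an irrational smooth and proper $k$-variety of dimension $d$ is geometrically irrational.
\end{corollary}

\subsection{The morphism of Larsen and Lunts}
Let $\mathbf K(\Var_k^{\leq d})$ be the Grothendieck group of $k$-varieties of dimension at most $d$, as in \cite{Ni,NO}. Let $\mathrm{SB}_k$ be the set of stable birational types over $k$.

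\begin{theorem}\label{theo:LL}
Assume that $p>C(d)$. There is a unique group morphism
$$\sbir\colon\mathbf K(\Var_k^{\leq d})\to\Z[\mathrm{SB}_k]$$
that maps the class of every smooth and proper variety to its stable birational type. It vanishes on $[\A^1_k\times X]$ whenever $\dim X<d$.
\end{theorem}
\begin{proof}
By $(\mathrm C_d)$ and induction on the dimension, classes of smooth projective varieties generate the group. This gives uniqueness.

Let $U$ be a smooth variety of dimension at most $d$. Choose a projective pair $(Y,D)$ and a subdivisor $D_\infty\subset D$, with a proper birational morphism $Y\setminus D_\infty\to U$. In $\Z[\mathrm{SB}_k]$, set
$$\sbir(U)=\{Y\}-\int_{D_\infty(v)=1}\wt v=\sum_W(-1)^{\codim W}\{W\},$$
where $W$ runs over the strata of $(Y,D_\infty)$. The integral does not change if we give the components of $D_\infty$ other positive multiplicities. Any two choices have a common modification, on which the two preimages of $D_\infty$ have the same support. So \eqref{eq:fiber} shows that $\sbir(U)$ is well defined.

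By construction, $\sbir$ is invariant under proper birational morphisms and under products with projective spaces, within dimension $d$. Hence it induces a morphism $\sbir_U$ on the subgroup of $\mathbf B(U)$ generated by the classes of dimension at most $d$: we evaluate $\sbir$ on any smooth model that is proper over $U$.

Let $Z\subsetneq U$ be a smooth closed subvariety, and let $E$ be the exceptional divisor of the blow-up $U'$ of $U$ along $Z$. Choose $Y$ such that $Y\setminus D_\infty$ is a modification of the pair $(U',E)$. Let $D_Z$ be the closure of the preimage of $E$. Comparing the alternating sums for $D_\infty$ and for $D_\infty\cup D_Z$, we find
$$\sbir(U)-\sbir(U\setminus Z)=\sum_{W\neq Y}(-1)^{\codim W-1}\sbir(W\setminus D_\infty),$$
where $W$ now runs over the strata of $(Y,D_Z)$. The right hand side is the image under $\sbir_U$ of $\int_{E(\rho(v))=1}\wt v$, computed on $Y\setminus D_\infty$. By \eqref{eq:fiber}, this integral is $\{E\}$. Since $E$ is a projective bundle over $Z$, we get
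$$\sbir(U)=\sbir(U\setminus Z)+\sbir(Z).$$

Every variety has a stratification by smooth subvarieties. Removing one closed stratum at a time, we see that $\sbir$ extends uniquely to an additive invariant. Finally, for smooth $X$ we have $\sbir(\A^1_k\times X)=\sbir(\PP^1_k\times X)-\sbir(X)=0$, and the general case follows by stratification.
\end{proof}

The bound on $p$ was used only through Theorem \ref{theo:comp}. Any improvement of that theorem therefore extends the results of this section to the corresponding primes, with no need for weak factorization.

\end{document}
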